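\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\frkg}{\mathfrak{g}}
\newcommand{\Nc}{\mathcal{N}}
\newcommand{\Dc}{\mathcal{D}}
\newcommand{\Hc}{\mathcal{H}}
\newcommand{\Fc}{\mathcal{F}}
\newcommand{\Kc}{\mathcal{K}}
\newcommand{\Uc}{\mathcal{U}}
\newcommand{\Yc}{\mathcal{Y}}
\newcommand{\Ec}{\mathcal{E}}
\newcommand{\bu}{\mathbf{u}}
\newcommand{\ba}{\mathbf{a}}
\newcommand{\bZ}{\mathbf{Z}}
\newcommand{\uM}{\underline{M}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ad}{\operatorname{ad}}
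\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}

\title[The hyperbolic Yang-Mills equation with random data]{Probabilistic well-posedness of the hyperbolic Yang-Mills equation below the scaling regularity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the hyperbolic Yang-Mills equation on $\T^d$, $d\geq 2$, for any compact structure group. The initial connection is a Gaussian field of regularity just below $s$, and the initial electric field vanishes. We prove almost sure local well-posedness for $s\geq 1/3$ if $d=2$ and for $s\geq(11d-14)/40$ if $d\geq3$. This is below the scaling-critical regularity in every dimension $d\geq 3$, including the physical one. For random initial data, it answers a question of Bringmann and Cao. The proof combines a para-controlled Ansatz with random atomic norms and a cancellation in the mean color current of high-frequency waves.
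\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $G$ be a compact Lie group and equip its Lie algebra $\frkg$ with an invariant inner product. A connection on $\R\times\T^d$ is a $\frkg$-valued one-form $A=A_\mu dx^\mu$. Its covariant derivative and curvature are
\[
D_\mu=\partial_\mu+[A_\mu,\cdot\,],\qquad F_{\mu\nu}=\partial_\mu A_\nu-\partial_\nu A_\mu+[A_\mu,A_\nu].
\]
The hyperbolic Yang-Mills equation is
\begin{equation}\tag{YM}\label{YM}
D^\nu F_{\nu\mu}=0,
\end{equation}
where indices are raised with the metric $\operatorname{diag}(-1,1,\dots,1)$. In the Lorenz gauge $\partial^\mu A_\mu=0$, it becomes
\begin{equation}\label{eq:wave}
(\partial_t^2-\Delta)A=\Nc(A),\qquad \Nc(A)_\mu:=Q(A,A)_\mu+[A^\nu,[A_\nu,A_\mu]],
\end{equation}
with the derivative nonlinearity
\begin{equation}\label{eq:Q}
Q(A,B)_\mu:=2[A^\nu,\partial_\nu B_\mu]-[A^\nu,\partial_\mu B_\nu].
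\end{equation}
The scaling $A\mapsto\lambda A(\lambda\,\cdot)$ singles out the Sobolev exponent $s_c=d/2-1$.

The deterministic Cauchy problem has a long history. In dimension $d=3$, global well-posedness is known for regular data \cite{EM82} and for data of finite energy \cite{KM95}; see \cite{ST16} for the Lorenz gauge and \cite{T03} for small data in $H^s$, $s>3/4$. In dimension $d\geq4$, the local theory approaches $s_c$ in \cite{KT99} and reaches it in \cite{OT19}. No deterministic theory is expected below $s_c$.

Gauge fields drawn from a probability measure are typically rough, and the corresponding \emph{parabolic} theory has advanced rapidly. The Yang-Mills Langevin dynamic was constructed locally in \cite{CCHS22,CCHS24}, and the heat flow was started from Gaussian data in \cite{CC23}. In \cite{BC23}, Bringmann and Cao gave a para-controlled treatment of the two-dimensional dynamic and posed two problems. The first, a global theory based on PDE arguments, was recently solved in \cite{BCHZ26}; see also \cite{CS26}. The second asks for the well-posedness of \eqref{YM} with random initial data and/or stochastic forcing. They described it as open in all spatial dimensions \cite[Section 1.2.2]{BC23}.

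Since the works of Bourgain \cite{B96} and Burq and Tzvetkov \cite{BT08}, randomness has been used to solve many dispersive equations beyond their deterministic thresholds. There are few such results for geometric wave equations. Krieger, L\"uhrmann, and Staffilani \cite{KLS23} proved global well-posedness of the Maxwell-Klein-Gordon equation on $\R^{1+4}$ for small, suitably randomized data slightly below $s_c=1$. Bringmann and Rodnianski \cite{BR23} solved a gauge-covariant wave equation in $1+2$ dimensions with white noise forcing, in which the scalar field does not act back on the gauge field. Both models are Abelian. Wave maps with Brownian data in $1+1$ dimensions are studied in \cite{BLS24,BJ25}. To our knowledge, no probabilistic well-posedness result at singular regularities was available for non-Abelian \eqref{YM}.

\subsection{Main result}

Let $\zeta$ be a $\frkg^d$-valued white noise on $\T^d$ and set
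\[
Z:=\langle\nabla\rangle^{-s-\frac d2}\zeta .
\]
Almost surely, $Z$ belongs to $H^{s'}$ for every $s'<s$ and does not belong to $H^s$. To a spatial connection $f\colon\T^d\to\frkg^d$ we associate the Cauchy data $\iota f$ given by
\begin{equation}\label{eq:iota}
A_j=f_j,\qquad A_0=0,\qquad \partial_tA_j=0,\qquad \partial_tA_0=\partial^jf_j\qquad(1\leq j\leq d).
\end{equation}
These data satisfy the Lorenz condition. Their electric field $F_{0j}$ vanishes, so the nonlinear Gauss constraint $D^jF_{j0}=0$ holds for every $f$.

Fix a real and even $\chi\in C_c^\infty(\R^d)$ that equals one near the origin. For dyadic $N$, let $P_{\leq N}$ be the multiplier with symbol $\chi(\xi/N)$. Finally, set
\[
s_2:=\frac13,\qquad s_d:=\frac{11d-14}{40}\quad(d\geq3).
\]

\begin{theorem}[Local well-posedness]\label{thm:main}
Let $d\geq2$ and $s_d\leq s<d/2<\sigma$. There are constants $c,C>0$ and a random variable $\Lambda\geq1$, with $\mathbb P(\Lambda>\lambda)\leq Ce^{-c\lambda}$, such that the following holds almost surely. Let $S\geq1$, let $\tau:=c(\Lambda+S)^{-C}$, and let $b\colon\T^d\to\frkg^d$ satisfy $\|b\|_{H^\sigma}\leq S$.
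\begin{enumerate}
\item[(i)] For every dyadic $N$, the smooth solution $A_{\leq N}$ of \eqref{YM} in the Lorenz gauge with data $\iota P_{\leq N}(Z+b)$ exists on $[0,\tau]\times\T^d$.
\item[(ii)] As $N\to\infty$, the solutions $A_{\leq N}$ converge, for every $s'<s$, in
\[
C^0_t\big([0,\tau];L^\infty\cap H^{s'}\big)\cap C^1_t\big([0,\tau];H^{s'-1}\big).
\]
\item[(iii)] The limit depends continuously on $b$. The limits for two choices of $\chi$ agree on their common time interval.
\end{enumerate}
\end{theorem}

\begin{remark}[Regularity]
We have $s_d<s_c$ for all $d\geq3$. For example, $s_3=19/40<1/2$ and $s_4=3/4<1$. In dimensions two and three the theorem includes $s<1/2$. In this range the term $[A^\nu,\partial_\mu A_\nu]$ has no classical meaning, even for fields in the H\"older space $C^s$. Nevertheless $\Nc(A_{\leq N})$ converges as a distribution, by (ii) and \eqref{eq:wave}, and no renormalization is needed.
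\end{remark}

\begin{remark}[Data and observables]
There is no smallness assumption, since the amplitude of $Z$ can be changed by rescaling the inner product on $\frkg$. The exceptional event does not depend on $b$, so $b$ may be an arbitrary function of $Z$. Since the connections converge uniformly, so do their Wilson loops along all piecewise $C^1$ space-time loops of bounded length.
\end{remark}

We now describe the proof. The Ansatz is
\begin{equation}\label{eq:ansatz}
A=\sum_M\big(\psi_M+\Phi_M\big)+r.
\end{equation}
The wave $\psi_M$ carries the data at frequency $M$ and has amplitude about $M^{-s}$. The term $\Phi_M$ is a smaller quadratic correction, and $r$ is a remainder in $H^{d/2+}$. Because low$\times$high interactions in $Q$ are not smoothing, $\psi_M$ has to solve the equation linearized at the low frequencies of $A$. This idea goes back to Bringmann \cite{B21} and to the random averaging operators of Deng, Nahmod, and Yue \cite{DNY24}. It is a dispersive counterpart of para-controlled calculus \cite{GIP15}; see also \cite{GKO24,BDNY24}.

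The main obstacle is a feedback loop. Two waves of frequency $M$ generate a low-frequency current of a priori size $M^{1-2s}$. This current changes the low frequencies of $A$, which in turn steer $\psi_M$. For $s<1/2$ the a priori gain of this loop is large, and it cannot be treated as a perturbation of a scheme in which the coefficients are independent of the waves. We use two ideas.
\begin{enumerate}
\item[(a)] \emph{Random atomic norms.} We construct finite sets $\Dc_M$ of bounded random functions, depending only on the data up to frequency $M$, with $\log|\Dc_M|=M^{o(1)}$. For \emph{every} remainder $r$, the low frequencies of $A$ lie in a bounded multiple of the absolutely convex hull of such a set. A union bound then gives probabilistic estimates that are uniform in $r$, with almost no loss.
\item[(b)] \emph{Cancellation in the mean current.} To leading order, the physical polarizations of $\psi_M$ are only rotated in color space. Their covariance therefore stays close to a multiple of $\sum_ae_a\otimes e_a$, where $(e_a)$ is an orthonormal basis of $\frkg$. The Lie bracket annihilates this tensor.
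\end{enumerate}
Both arguments work for complex remainders, so Cauchy's estimate replaces all difference estimates.

The convex hull argument in (a) is related to the atomic spaces of \cite{KoT05} and to the $\ell^1$-based norms in \cite{BDNY24}. The trace identity in (b) is the one used for the parabolic equation in \cite[Section 5]{BC23}. The transport of color by high-frequency waves is familiar from the kinetic theory of the quark-gluon plasma \cite{BI02}.

\subsection{Open problems}

We do not treat stochastic forcing or rough random electric fields. Both require solving the Gauss constraint at low regularity. Theorem \ref{thm:main} is also local in time, and the exponents $s_d$ are not expected to be optimal. Heuristically, the linear response of the waves at frequency $M$ has size $M^{-2s}$ in every dimension, which suggests that the true threshold is $s=0$.

\subsection{Overview of the article}

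Section \ref{sec:prelim} fixes the parameters and collects deterministic tools. Section \ref{sec:ansatz} defines the Ansatz. Section \ref{sec:objects} constructs the atomic norms and contains all the probabilistic estimates. Section \ref{sec:mean} treats the mean current. Section \ref{sec:nonlinear} contains the remaining nonlinear estimates and the proof of Theorem \ref{thm:main}.

\section{Preliminaries}\label{sec:prelim}

\subsection{Parameters}

Implicit constants may depend on $d,s,\sigma,\frkg$, and $\chi$. We set
\[
\gamma:=\frac56,\qquad\gamma':=\frac78,\qquad
\beta:=\begin{cases}1/4,&d=2,\\1/2,&d\geq3,\end{cases}\qquad p:=s+\gamma(s+\beta).
\]

\begin{lemma}\label{lem:param}
If $s\geq s_d$, the following numbers are positive:
\begin{align*}
\theta_1&:=s-(1-\gamma)\tfrac d2, &
\theta_2&:=2s-\tfrac12-\gamma(\tfrac12-s)_+-\gamma(\tfrac d2-1),\\
\theta_3&:=2s+\tfrac d2-1-\gamma'(d-1-\beta), &
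\theta_4&:=s+\gamma p-\tfrac d2,\\
\theta_5&:=(1+\gamma)s-\tfrac d2+1.
\end{align*}
\end{lemma}

\begin{proof}
Each $\theta_j$ increases with $s$, so let $s=s_d$. For $d=2$ the five values are $\frac16,\frac1{36},\frac1{96},\frac7{432},\frac{11}{18}$. For $d\geq3$ they are
\[
\frac{23d-42}{120},\quad\frac{4d-11}{30}-\frac{\mathbf 1_{d=3}}{48},\quad\frac{14d-31}{80},\quad\frac{281d-774}{1440},\quad\frac{d+86}{240}.\qedhere
\]
\end{proof}

We fix $\eps>0$ sufficiently small relative to $s$ and the $\theta_j$. Decreasing $\sigma$ if necessary, we assume that $\sigma=d/2+\eps$. An exponent written $\theta+$ stands for $\theta+C_d\eps$. In particular $M^{-\theta_j+}\leq M^{-2\eps}$.

The letters $K,L,M,N$ denote dyadic integers unless stated otherwise. Let $\uM$ be the largest dyadic integer not exceeding $M^\gamma$, and let $n_M:=\log_2M$. We fix a dyadic $M_0$ such that
\begin{equation}\label{eq:M0}
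10\uM(n_M+1)\leq\tfrac14M^{\gamma'}\quad\text{and}\quad M^{\gamma'}\leq\tfrac1{100}M\qquad\text{for all }M\geq M_0.
\end{equation}

\subsection{Harmonic analysis}

We use the normalized measure on $\T^d=(\R/2\pi\Z)^d$. The \emph{frequency} of the mode $\xi\in\Z^d$ is $|\xi|_\infty$. For real $K>0$, $\pi_{\leq K}$ is the sharp projection onto frequencies at most $K$, and $\pi_{>K}:=1-\pi_{\leq K}$. We also set
\[
\Omega_M:=\{\xi\in\Z^d\colon M/4\leq|\xi|_\infty\leq2M\}.
\]
For $\alpha\geq0$, we have the standard product estimates
\begin{equation}\label{eq:product}
\begin{aligned}
\|fh\|_{H^\alpha}&\lesssim\|f\|_{L^\infty}\|h\|_{H^\alpha}+\|f\|_{H^\alpha}\|h\|_{L^\infty},\\
\|fh\|_{H^{\sigma-1}}&\lesssim\|f\|_{H^\sigma}\|h\|_{H^{\sigma-1}}.
\end{aligned}
\end{equation}
If $f$ has frequencies $\lesssim M$, then also
\begin{equation}\label{eq:productM}
\|fh\|_{H^\alpha}\lesssim\|f\|_{L^\infty}\big(M^\alpha\|h\|_{L^2}+\|h\|_{H^\alpha}\big).
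\end{equation}
To see this, split $h$ at frequency $CM$. Above this frequency, the dyadic pieces of $h$ remain almost orthogonal after multiplication by $f$.

Our only dispersive input is a counting estimate of a well-known type; see e.g.\ \cite{BDNY24}.

\begin{lemma}[Counting estimate]\label{lem:count}
Let $k\in\Z^d$ with $\langle k\rangle\sim K$, and let $m\in\R$. Then
\[
\sum_{|\eta|\lesssim L}\big\langle|k-\eta|\pm|\eta|-m\big\rangle^{-2}\lesssim L^d\min(K,L)^{-2\beta}.
\]
\end{lemma}

\begin{proof}
We may assume $k\neq0$. Put $\mu:=\min(K,L)$, $r_1:=|\eta|$, and $r_2:=|k-\eta|$. The function $r_2\pm r_1$ is Lipschitz in $\eta$. It therefore suffices to bound the volume of $\{r_1\lesssim L,\ |r_2\pm r_1-m|\lesssim1\}$ uniformly in $m$.

Let $\varrho\leq r_1$ be the distance from $\eta$ to the line $\R k$. After integrating over rotations about this line, Lebesgue measure becomes a constant multiple of
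\[
\varrho^{d-3}\,\frac{r_1r_2}{|k|}\,dr_1\,dr_2,\qquad\text{and}\qquad\frac{r_1r_2}{|k|}\lesssim\frac{L(L+K)}K\lesssim\frac{L^2}\mu .
\]
The pair $(r_1,r_2)$ ranges over a set of area $O(L)$. For $d\geq3$, the volume is therefore $O(L^d/\mu)$. For $d=2$, the region $\varrho\leq\varrho_0$ contributes $O(L\varrho_0)$ and its complement contributes $O(L^3/(\mu\varrho_0))$. Choose $\varrho_0=L\mu^{-1/2}$.
\end{proof}

\subsection{Function spaces and wave propagator}

From now on, connections take values in the complexification $\frkg_\C^{1+d}$. The Lie bracket and the inner product are extended bilinearly, and $\top$ denotes the corresponding transpose. Norms are the usual Hermitian ones.

We write $u[t]=(u(t),\partial_tu(t))$ and $\Hc^\sigma:=H^\sigma\times H^{\sigma-1}$. The symbol $\partial u$ denotes the space-time gradient. For $\tau\leq1$, let $\Yc$ be the complex Banach space $C^0_tH^\sigma\cap C^1_tH^{\sigma-1}$ on $[0,\tau]$, with norm $\sup_t\|u[t]\|_{\Hc^\sigma}$. If $(\partial_t^2-\Delta)u=F$, then
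\begin{equation}\label{eq:energy}
\|u\|_\Yc\lesssim\|u[0]\|_{\Hc^\sigma}+\|F\|_{\Yc'},\qquad
\|F\|_{\Yc'}:=\max_\pm\sup_{t\leq\tau}\Big\|\int_0^te^{\mp it'|\nabla|}F(t')\,dt'\Big\|_{H^{\sigma-1}}.
\end{equation}
This follows by solving the equations for $\partial_tu\pm i|\nabla|u$. Note that $\|F\|_{\Yc'}\leq\tau\|F\|_{L^\infty_tH^{\sigma-1}}$.

A pair $\bu=(u,\dot u)$ without zero mode is identified with its half-waves
\[
u^\pm:=\tfrac12\big(u\pm(i|\nabla|)^{-1}\dot u\big).
\]
Operator norms on such pairs always refer to the $L^2$-norm of $(u^+,u^-)$. In these variables, Duhamel's formula reads $u[t]=U(t)u[0]+\int_0^tU(t-t')JF(t')dt'$, where
\[
U(t):=\operatorname{diag}\big(e^{it|\nabla|},e^{-it|\nabla|}\big),\qquad JF:=(2i|\nabla|)^{-1}(F,-F).
\]
We regard $Q$ as a bilinear function of Cauchy pairs. In it, the derivative $\partial_\nu$ acts on $u^\pm$ with symbol $i|\xi|v^\pm_\nu(\xi)$, where
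\[
v^\pm(\xi):=(\pm1,\xi/|\xi|)
\]
is a null covector.

\begin{lemma}[Classical solutions]\label{lem:classical}
Let $f$ be smooth and $\frkg^d$-valued, and let $A\in\Yc$ solve \eqref{eq:wave} with $A[0]=\iota f$. Then $A$ is the only such solution. It is smooth and real, and it satisfies \eqref{YM} and $\partial^\mu A_\mu=0$.
\end{lemma}

\begin{proof}
Since $\sigma>d/2$, uniqueness and persistence of regularity follow from the classical energy method. Reality follows from uniqueness. With $\Upsilon:=\partial^\mu A_\mu$, equation \eqref{eq:wave} is equivalent to $D^\nu F_{\nu\mu}=-D_\mu\Upsilon$. Since $D^\mu D^\nu F_{\nu\mu}=0$, we get $D^\mu D_\mu\Upsilon=0$. At time zero, $\Upsilon=0$ by \eqref{eq:iota}, and $D_0\Upsilon=-D^jF_{j0}=0$. Hence $\Upsilon=0$.
\end{proof}

\section{Para-controlled Ansatz}\label{sec:ansatz}

We allow $N=\infty$, with $P_{\leq\infty}$ the identity, and we suppress $N$ from the notation. Set
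\[
Z_M:=(\pi_{\leq M}-\pi_{\leq M/2})Z,\qquad\bZ_M:=\iota P_{\leq N}Z_M,\qquad\Fc_M:=\sigma(\pi_{\leq M}Z).
\]
For fixed $M$, the pair $\bZ_M$ takes only $O(1)$ different values as $N$ varies. It is Gaussian, it is independent of $\Fc_{M/2}$, and its covariance operator has norm $\lesssim M^{-2s-d}$.

Let $\Nc'(a)u$ be the linearization of $\Nc$ at $a$. It is the sum of $Q(a,u)$, $Q(u,a)$, and terms that are quadratic in $a$ and contain no derivatives. Define
\[
V(a[t]):=J\Nc'(a(t)),\qquad(\Kc_au)[t]:=\int_0^tU(t-t')V(a[t'])u[t']\,dt'.
\]
Let $\mathcal P_M$ be the set of dyadic pairs $L,L'\geq M_0$ with $\max(L,L')=M$ and $\min(L,L')>\uM$.

\begin{definition}[Para-controlled components]\label{def:ansatz}
Let $r\in\Yc$. For $M\geq M_0$, define recursively
\begin{align*}
a_M&:=\pi_{\leq\uM}r+\sum_{M_0\leq L\leq\uM}u_L,&
\psi_M&:=\sum_{n=0}^{n_M}\Kc_{a_M}^n\,U(\cdot)\bZ_M,\\
q_M&:=\sum_{(L,L')\in\mathcal P_M}Q(\psi_L,\psi_{L'}),&
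\Phi_M&:=\sum_{n=0}^{n_M}\Kc_{a_M}^n\int_0^{\,\cdot}U(\cdot-t')J\pi_{>M^{\gamma'}}q_M(t')\,dt',
\end{align*}
and $u_M:=\psi_M+\Phi_M$. Let $u_M^\sharp$ be the sum of the two terms with $n=n_M$.
\end{definition}

We truncate the Dyson series to obtain exact frequency localization. By induction and \eqref{eq:M0}, $a_M$ has frequencies at most $5\uM$ and $\psi_M$ has Fourier support in $\Omega_M$. The frequencies of $\Phi_M$ lie between $M^{\gamma'}/2$ and $5M$. Each object in Definition \ref{def:ansatz} is a continuous polynomial in $r\in\Yc$. Moreover, $u_M[0]=\bZ_M$ and
\[
(\partial_t^2-\Delta)u_M=\Nc'(a_M)(u_M-u_M^\sharp)+\pi_{>M^{\gamma'}}q_M .
\]
Put $A_{<M}:=r+\sum_{M_0\leq L<M}u_L$ and
\begin{equation}\label{eq:error}
\Ec_M:=\Nc(A_{<M}+u_M)-\Nc(A_{<M})-\Nc'(a_M)u_M-q_M+\Nc'(a_M)u_M^\sharp .
\end{equation}
For $N<\infty$, only finitely many $u_M$ are non-zero. Telescoping the nonlinearity then gives the following.

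\begin{proposition}\label{prop:reduction}
Let $N<\infty$ and suppose that $r\in\Yc$ solves
\begin{equation}\label{eq:r}
\begin{aligned}
(\partial_t^2-\Delta)r&=\Nc(r)+\sum_{M\geq M_0}\big(\Ec_M+\pi_{\leq M^{\gamma'}}q_M\big),\\
r[0]&=\iota P_{\leq N}\big(\pi_{\leq M_0/2}Z+b\big).
\end{aligned}
\end{equation}
Then $A=r+\sum_Mu_M$ belongs to $\Yc$ and solves \eqref{eq:wave} with data $\iota P_{\leq N}(Z+b)$.
\end{proposition}

One part of $q_M$ needs separate treatment. Let $\bZ_M^*$ be an independent copy of $\bZ_M$, and define $\psi_M^*$ like $\psi_M$, with data $\bZ_M^*$ and the \emph{same} coefficient $a_M$. The \emph{mean current} is
\begin{equation}\label{eq:mean}
m_M:=\E^*Q(\psi_M^*,\psi_M^*),
\end{equation}
where $\E^*$ integrates over $\bZ_M^*$ only. The covariance of $\bZ_M^*$ only pairs opposite modes, and each application of $\Kc_{a_M}$ shifts frequencies by at most $10\uM$. Hence
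\begin{equation}\label{eq:meansupp}
m_M\text{ has frequencies at most }20\uM n_M\leq M^{\gamma'}/2 .
\end{equation}

\section{Stochastic objects and atomic norms}\label{sec:objects}

The coefficient $a_M$ depends on $r$, and the solution $r$ of \eqref{eq:r} depends on all of $Z$. Thus $a_M$ is not independent of $\bZ_M$. In this section we expand it in functions that are.

\subsection{Dictionaries}

For a pair $\bu=(u,\dot u)$, let
\[
\tn{\bu}_M:=\|u\|_{L^\infty}+M^{-1}\|(\nabla u,\dot u)\|_{L^\infty}.
\]
To \emph{normalize} $\bu$ at scale $M$ means to divide it by $\tn{\bu}_M$, with the convention $0/0=0$. We will construct increasing finite families $\Dc_M$, called \emph{dictionaries}, with three properties:
\begin{enumerate}
\item[(D1)] $\Dc_M$ has a deterministic index set, and its elements are $\Fc_M$-measurable.
\item[(D2)] Every $\bu\in\Dc_M$ has frequencies at most $5M$ and satisfies $\tn{\bu}_M\leq1$.
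\item[(D3)] $\Dc_M$ contains the normalizations of $(e^{ik\cdot x}e,0)$ and $(0,e^{ik\cdot x}e)$, for all $|k|_\infty\leq5M$ and all $e$ in a fixed basis of $\frkg^{1+d}$.
\end{enumerate}
For a pair $\mathbf f$ with frequencies at most $5M$, its \emph{atomic norm} is
\[
\|\mathbf f\|_{\Dc_M}:=\min\Big\{\sum_{\bu\in\Dc_M}|\lambda_\bu|\colon\mathbf f=\sum_{\bu\in\Dc_M}\lambda_\bu\bu,\ \lambda_\bu\in\C\Big\}.
\]
By (D2), (D3), Cauchy-Schwarz, and $\sigma>d/2$,
\begin{equation}\label{eq:atomic}
\tn{\mathbf f}_M\leq\|\mathbf f\|_{\Dc_M}\lesssim\|\mathbf f\|_{\Hc^\sigma}.
\end{equation}

For $M<M_0$, let $\Dc_M$ consist of the elements required by (D3) at scales up to $M$. Now let $M\geq M_0$, and suppose that the dictionaries at smaller scales have been defined. Write $V(\ba)=V_1(\ba)+V_2(\ba,\ba)$, with $V_1$ linear and $V_2$ bilinear.

If $\bu,\bu'\in\Dc_{\uM}$, then $V_1(\bu)$ and $V_2(\bu,\bu')$ have norm $O(1)$ on pairs with frequencies at least $M^{\gamma'}/2$. Indeed, their outputs have frequencies at least $M^{\gamma'}/4$, and $\tn{\bu}_{\uM}\leq1$. This handles the terms in which no derivative falls on the argument. For the other terms, write $|\nabla|=-\sum_j\partial_j(\partial_j/|\nabla|)$ and use
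\[
|\nabla|^{-1}u\,\partial_j=|\nabla|^{-1}\partial_j\,u-|\nabla|^{-1}(\partial_ju).
\]
After multiplication by a fixed small constant, these operators have norm at most one. We call the resulting operators the \emph{letters} of scale $M$. A \emph{word} of scale $M$ is a product
\begin{equation}\label{eq:word}
T=\prod_{i=1}^nU(-t_i)V^{(i)}U(t_i),\qquad0\leq n\leq n_M,\quad t_i\in[0,1],
\end{equation}
where each $V^{(i)}$ is a letter. Words of scale $M$ are $\Fc_{\uM}$-measurable. By \eqref{eq:M0}, they shift frequencies by at most $M^{\gamma'}/4$ and have norm at most one on frequencies above $M^{\gamma'}$.

\begin{definition}[Stochastic objects]\label{def:objects}
Let $t\in[0,1]$ and let $I\subset[0,1]$ be an interval. The \emph{linear objects} of scale $M$ are the pairs $U(t)T\bZ_M$, where $T$ is a word of scale $M$. For $(L,L')\in\mathcal P_M$ and words $T,T'$ of scales $L,L'$, set
\begin{equation}\label{eq:B}
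B^\pm:=\int_Ie^{\mp it'|\nabla|}Q\big(U(t')T\bZ_L,U(t')T'\bZ_{L'}\big)\,dt',\qquad\overline{B}{}^\pm:=\E\big[B^\pm\,\big|\,\Fc_{\uM}\big].
\end{equation}
The \emph{quadratic objects} of scale $M$ are the pairs
\[
U(t)T''(2i|\nabla|)^{-1}\pi_{>M^{\gamma'}}(B^+,-B^-),
\]
where $T''$ is a word of scale $M$. The \emph{low-frequency objects} of scale $M$ are the functions $\pi_{\leq M^{\gamma'}}(B^\pm-\overline B{}^\pm)$. In each case, all values of $N$ are allowed.
\end{definition}

Call an object a \emph{grid object} if all its time parameters, including the endpoints of $I$, lie in $M^{-100d}\Z$. We define $\Dc_M$ to consist of $\Dc_{M/2}$, the elements in (D3), and the normalized linear and quadratic grid objects of scale $M$. Properties (D1)--(D3) hold, which completes the recursion.

\begin{proposition}[Control of the stochastic objects]\label{prop:objects}
There is a random variable $\Lambda\geq1+\|Z\|_{L^2}^2$ with $\mathbb P(\Lambda>\lambda)\leq Ce^{-c\lambda}$ such that, for all $M\geq M_0$:
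\begin{enumerate}
\item[(i)] every linear object has $\Dc_M$-norm at most $\Lambda M^{-s+\eps/2}$;
\item[(ii)] every quadratic object has $\Dc_M$-norm at most $\Lambda M^{-p+\eps/2}$;
\item[(iii)] every low-frequency object has $H^{\sigma-1}$-norm at most $\Lambda M^{-2\eps}$.
\end{enumerate}
\end{proposition}

\subsection{Proof of Proposition \ref{prop:objects}}

We need a bound on the number of objects and a variance estimate.

\begin{lemma}[Entropy]\label{lem:entropy}
For every $\delta>0$, there are at most $\exp(C_\delta M^\delta)$ grid objects of scale $M$.
\end{lemma}

\begin{proof}
Let $h_M$ be the logarithm of the size of the index set of $\Dc_M$. A grid object is specified by $O(\log M)$ elements of $\Dc_{\uM}$, by $O(\log M)$ grid times, and by $O(\log M)$ further choices from sets of bounded size. The logarithm of the number of grid objects is therefore at most $C\log M\,(h_{\uM}+\log M)$. Summing over the smaller scales, we get
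\[
h_M\leq C\log M\,(h_{\uM}+\log M).
\]
Since $\uM\leq M^\gamma$ and $\gamma<1$, induction gives $h_M\leq C_\delta M^\delta$.
\end{proof}

\begin{lemma}[Variance]\label{lem:variance}
In \eqref{eq:B}, let $L_*:=\min(L,L')$. Let $h$ be $\Fc_{\uM}$-measurable, with Fourier support in $\{\langle k\rangle\sim K\}$. Conditionally on $\Fc_{\uM}$, the standard deviation of $\langle h,B^\pm\rangle$ is
\[
\lesssim M^{1-s-\frac d2}L_*^{-s}\min(K,L_*)^{-\beta}\,\|h\|_{L^2}.
\]
\end{lemma}

\begin{proof}
The words $T,T'$ are $\Fc_{\uM}$-measurable, and $(\bZ_L,\bZ_{L'})$ is independent of $\Fc_{\uM}$. The pairing $\langle h,B^\pm\rangle$ is a bilinear form evaluated at $(T\bZ_L,T'\bZ_{L'})$. After integration in time, its kernel on $\Omega_L\times\Omega_{L'}$ is bounded by a sum over signs of
\[
CM\,|\widehat h(\xi+\eta)|\,\big\langle|\xi+\eta|\pm|\xi|\pm|\eta|\big\rangle^{-1}.
\]
Fix $k=\xi+\eta$ and sum over the variable at scale $L_*$. By Lemma \ref{lem:count}, the Hilbert-Schmidt norm of the kernel is $\lesssim ML_*^{d/2}\min(K,L_*)^{-\beta}\|h\|_{L^2}$.

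Now write $T\bZ_L$ and $T'\bZ_{L'}$ as images of a standard real Gaussian vector under operators of norm $\lesssim L^{-s-d/2}$ and $\lesssim(L')^{-s-d/2}$. Composing with these operators multiplies the Hilbert-Schmidt bound by their norms. The variance of a quadratic form in a standard Gaussian vector is at most twice its squared Hilbert-Schmidt norm. This proves the claim, including the case $L=L'$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:objects}]
We condition on $\Fc_{\uM}$ and first estimate a single object. Evaluation at a point is a functional of norm $\lesssim K^{d/2}$ on $L^2$-functions with frequencies $\lesssim K$.

Let $(u,\dot u)$ be a linear object. Each component of $(u,M^{-1}\nabla u,M^{-1}\dot u)$ at a given point is a centered Gaussian with standard deviation $\lesssim M^{d/2}M^{-s-d/2}=M^{-s}$.

Next, consider a quadratic object. We have $\overline B{}^\pm=0$ if $L\neq L'$. If $L=L'$, then $\overline B{}^\pm$ has frequencies at most $M^{\gamma'}/2$, as in \eqref{eq:meansupp}. Quadratic objects are therefore centered. Decompose $\pi_{>M^{\gamma'}}B^\pm$ into dyadic pieces, with $M^{\gamma'}\lesssim K\lesssim M$. The word $T''$ keeps the $K$-th piece at frequencies $\lesssim K$. By Lemma \ref{lem:variance}, this piece contributes a pointwise standard deviation
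\[
\lesssim K^{\frac d2-1}M^{1-s-\frac d2}L_*^{-s}\min(K,L_*)^{-\beta}\lesssim M^{-s-\gamma s-\gamma\beta}=M^{-p}.
\]
Here we used $d\geq2$ and $K,L_*\gtrsim M^\gamma$. Summing over $K$ costs a factor $\log M$.

A low-frequency object vanishes unless $L_*\sim M$. Its $k$-th Fourier coefficient then has standard deviation $\lesssim M^{1-2s-d/2}\langle k\rangle^{-\beta}$. The $H^{\sigma-1}$-norm of this sequence of bounds is
\[
\lesssim M^{1-2s-\frac d2}M^{\gamma'(\sigma-1+\frac d2-\beta)}=M^{-\theta_3+}.
\]

All these random variables are centered polynomials of degree at most two in Gaussians. Each exceeds $\lambda M^{\eps/4}$ times its standard deviation with conditional probability at most $C\exp(-c\lambda M^{\eps/4})$; see \cite[Theorem 6.7]{J97}. The supremum of a trigonometric polynomial of degree $5M$ is controlled by its values at $O(M^d)$ points. We apply Lemma \ref{lem:entropy} with $\delta=\eps/8$ and take a union bound over grid objects, points, Fourier modes, and $M$. For large $\lambda$, outside an event of probability $Ce^{-c\lambda}$, we obtain (i)--(iii) for all grid objects, with $C\lambda$ in place of $\Lambda$ and with $\tn{\cdot}_M$ in place of the $\Dc_M$-norm. By the definition of $\Dc_M$, these two norms agree on linear and quadratic grid objects.

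It remains to remove the grid. An object has $O(\log M)$ time parameters. As an element of $\Hc^\sigma$, or of $H^{\sigma-1}$ in case (iii), it is Lipschitz in each of them with constant $\lesssim M^{10d}(1+\|Z\|_{L^2}^2)$. Its distance from a grid object is thus $\lesssim M^{-80d}(1+\|Z\|_{L^2}^2)$. We conclude by \eqref{eq:atomic} and the exponential tail of $\|Z\|_{L^2}^2$.
\end{proof}

\subsection{Uniform bounds on the Ansatz}

The realization of $Z$ is now fixed, with $\Lambda<\infty$. In the rest of the article we assume
\begin{equation}\label{eq:standing}
R\geq\Lambda,\qquad\tau\leq c_0R^{-2},\qquad\|r\|_\Yc\leq R,
\end{equation}
where $c_0>0$ is a small constant. All estimates are uniform in $N\leq\infty$ and $t\in[0,\tau]$.

\begin{proposition}\label{prop:uniform}
For all $M\geq M_0$,
\begin{gather}
\|a_M[t]\|_{\Dc_{\uM}}\lesssim R,\qquad
\|\psi_M[t]\|_{\Dc_M}\lesssim\Lambda M^{-s+\eps},\qquad
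\|\Phi_M[t]\|_{\Dc_M}\lesssim\Lambda M^{-p+\eps},\label{eq:uniform}\\
\|u_M^\sharp[t]\|_{\Dc_M}\lesssim\Lambda M^{-100d},\qquad
\|\psi_M^\pm(t)\|_{L^2}\lesssim\|Z_M\|_{L^2},\label{eq:uniform2}\\
\big\|\pi_{\leq M^{\gamma'}}q_M-m_M\big\|_{\Yc'}\lesssim\Lambda M^{-\eps}.\label{eq:fluct}
\end{gather}
\end{proposition}

\begin{proof}
Suppose that $\|a_L[t]\|_{\Dc_{\underline L}}\leq C_1R$ for all $M_0\leq L\leq M$ and all $t$. Then $V(a_L[t])$ is a linear combination of letters of scale $L$, and the moduli of the coefficients sum to at most $R_1:=C(C_1R)^2$. We choose $c_0$, depending on $C_1$, so that $\tau R_1\leq2^{-100d}$.

By Definition \ref{def:ansatz},
\begin{equation}\label{eq:dyson}
\psi_L[t]=\sum_{n=0}^{n_L}\int_{0<t_n<\dots<t_1<t}U(t)\,\mathbf T_L(\vec t\,)\,\bZ_L\,d\vec t,
\end{equation}
where $\mathbf T_L(\vec t\,):=\prod_{i=1}^nU(-t_i)V(a_L[t_i])U(t_i)$. For each $\vec t$, this operator lies in $R_1^n$ times the absolutely convex hull of the words of scale $L$. The domain of integration has volume at most $\tau^n$. The bounds on $\psi_M$ now follow from Proposition \ref{prop:objects}(i) and the operator bound for words.

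Next, insert \eqref{eq:dyson} twice into $q_M(t')$, with time variables $\vec t$ and $\vec t\,'$. In the formula for $\Phi_M[t]$, denote the time variables of $\Kc_{a_M}^{n''}$ by $t_1''>\dots>t_{n''}''$. Perform the integration in $t'$ first. It runs over the possibly empty interval
\[
I=\big[\max(t_1,t_1'),\,t''_{n''}\big].
\]
Here $t_1=0$ if $n=0$, likewise for $t_1'$, and $t''_0=t$. None of the three operators $\mathbf T$ depends on $t'$. For fixed outer time variables, the inner integral therefore lies in $R_1^{n+n'+n''}$ times the absolutely convex hull of the quadratic objects. We apply Proposition \ref{prop:objects}(ii), integrate, and sum over $n,n',n''$ and the $O(\log M)$ pairs in $\mathcal P_M$. This gives the bound on $\Phi_M$. The terms in $u_M^\sharp$ carry the extra factor $(\tau R_1)^{n_M}\leq M^{-100d}$.

The same expansion expresses $\int_0^te^{\mp it'|\nabla|}q_M\,dt'$ in terms of the functions $B^\pm$. By bilinearity in $(\mathbf T_L,\mathbf T_{L'})$, replacing each $B^\pm$ by $\overline B{}^\pm$ in this expansion gives $\int_0^te^{\mp it'|\nabla|}m_M\,dt'$. Thus \eqref{eq:fluct} follows from \eqref{eq:meansupp} and Proposition \ref{prop:objects}(iii).

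The constants obtained so far do not depend on $C_1$. Since the dictionaries increase, \eqref{eq:atomic} and the bounds at smaller scales give
\[
\|a_{2M}[t]\|_{\Dc_{\underline{2M}}}\leq CR+C\Lambda\sum_LL^{-s+\eps}\leq C_1R,
\]
provided that $C_1$ is large. The same estimate, with an empty sum, holds for $a_{M_0}$. This closes the induction.
\end{proof}

\section{The mean current}\label{sec:mean}

The trivial bound on $m_M$ is $M^{1-2s}$, which grows when $s<1/2$. We improve it by almost half a power of $M$.

\begin{proposition}[Mean current]\label{prop:mean}
Under \eqref{eq:standing}, we have $\|m_M\|_{\Yc'}\lesssim(1+\tau R^C)M^{-\eps}$.
\end{proposition}

Split the two arguments in \eqref{eq:mean} into half-waves. We write $m_M=m_M^{\mathrm{eq}}+m_M^{\mathrm{op}}$, according to whether the two signs are equal or opposite. Both parts satisfy \eqref{eq:meansupp}. We will use the following consequence of Cauchy-Schwarz: for a kernel $\Gamma$ on $\Omega_M\times\Omega_M$,
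\begin{equation}\label{eq:CS}
\Big\|\sum_{\xi+\eta=k}|\Gamma(\xi,\eta)|\Big\|_{\ell^2_k}\lesssim M^{\frac d2}\|\Gamma\|_{\mathrm{HS}}\lesssim M^d\|\Gamma\|_{\mathrm{op}}.
\end{equation}

\begin{lemma}[Equal signs]\label{lem:equal}
We have $\|m_M^{\mathrm{eq}}\|_{\Yc'}\lesssim M^{-2s+\gamma(\frac d2-1)+}$.
\end{lemma}

\begin{proof}
By the expansion in the proof of Proposition \ref{prop:uniform}, it suffices to estimate the equal-sign part of $\overline B{}^\pm$ for $L=L'=M$. The cross-covariance of $T\bZ_M$ and $T'\bZ_M$ has operator norm $\lesssim M^{-2s-d}$. Its kernel is supported where $|\xi+\eta|_\infty\leq20\uM n_M$. There, the phases $|\xi|+|\eta|\pm|\xi+\eta|$ have size $M$. The time integral thus gains a factor $M^{-1}$, which cancels the derivative in $Q$. By \eqref{eq:CS}, the $L^2$-norm is $\lesssim M^{-2s}$. The frequency support then gives the bound in $H^{\sigma-1}$.
\end{proof}

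\begin{lemma}[Opposite signs]\label{lem:opposite}
Let $\rho_M:=M^{-\frac12+\gamma(\frac12-s)_++\eps}$. Then
\[
\|m_M^{\mathrm{op}}(t)\|_{L^2}\lesssim R^C\rho_M\,M^{1-2s}.
\]
\end{lemma}

\begin{proof}
Write $a:=a_M$. By \eqref{eq:atomic} and \eqref{eq:uniform},
\begin{equation}\label{eq:abounds}
\|a\|_{L^\infty}\lesssim R,\qquad M^{-\frac12}\|a\|_{H^{1/2}}+M^{-1}\|\partial a\|_{L^2}\lesssim R\rho_M .
\end{equation}
In this proof, all operators are compressed to functions with Fourier support in $\Omega_M$, and they are identified with their kernels in Fourier space.

Call an operator \emph{small} if its Hilbert-Schmidt norm is $\lesssim R^C\rho_MM^{d/2}$, uniformly in $t$. We write $\approx$ for equality up to a small operator. Smallness is preserved under composition with operators of norm $\lesssim R^C$, and under multiplication of the kernel by a bounded function of $(\xi,\eta)$. By Plancherel and \eqref{eq:abounds}, a kernel is small if it is bounded by
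\begin{equation}\label{eq:small}
CM^{-1}\big(|\widehat a|+|\widehat{\partial a}|+|\widehat{a\otimes a}|\big)(\xi-\eta).
\end{equation}

\emph{Step 1: Reduction to the covariance.} Let $V=V(a[t])$, and let $\Uc(t,t')$ be the propagator of $\operatorname{diag}(i|\nabla|,-i|\nabla|)+V$. Since $\|V\|_{\mathrm{op}}\lesssim R^2$, it has norm $O(1)$. By \eqref{eq:M0}, the compression does not affect the terms of $\psi_M^*$. The rest of the Dyson series of $\Uc$ has norm $O(M^{-100d})$. We may therefore replace $\psi_M^*[t]$ by
\[
\Uc(t,0)\bZ_M^*=:M^{-s-\frac d2}\big(X^+(t)\,\mathfrak x,\ X^-(t)\,\mathfrak x\big).
\]
Here $\mathfrak x$ is a standard real Gaussian vector and $\|X^\pm\|_{\mathrm{op}}\lesssim1$.

Let $\Gamma_{\nu\mu}:=X_\nu^+(X_\mu^-)^\top$. This kernel takes values in $\frkg_\C\otimes\frkg_\C$, and we write $[\Gamma_{\nu\mu}]$ for its image under the Lie bracket. By \eqref{eq:Q}, the signs $(+,-)$ contribute to the $k$-th Fourier coefficient of $(m_M^{\mathrm{op}})_\mu$ the term
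\[
M^{-2s-d}\sum_{\xi+\eta=k}i|\eta|\Big(2v^{-,\nu}(\eta)\,[\Gamma_{\nu\mu}]-v^-_\mu(\eta)\,[\Gamma^\nu{}_\nu]\Big)(\xi,\eta).
\]
The signs $(-,+)$ give the same expression with the two waves exchanged. By \eqref{eq:CS}, it suffices to prove
\begin{equation}\label{eq:goal}
v^{-,\nu}(\eta)\,\Gamma_{\nu\mu}\approx0,\qquad v^{+,\nu}(\xi)\,\Gamma_{\mu\nu}\approx0,\qquad[\Gamma^\nu{}_\nu]\approx0 .
\end{equation}

\emph{Step 2: The covariance is almost translation invariant.} Let $\Sigma_0$ be the full covariance of $M^{s+d/2}\bZ_M^*$, so that $\Gamma$ is a block of $\Sigma:=\Uc\Sigma_0\Uc^\top$. Put $\mathsf p_j:=-i\partial_j$. The kernel of $\Sigma_0$ is supported on $\xi+\eta=0$, and hence
\[
(\xi_j+\eta_j)\Sigma=\mathsf p_j\Sigma+\Sigma\mathsf p_j^\top=[\mathsf p_j,\Uc]\Sigma_0\Uc^\top+\Uc\Sigma_0[\mathsf p_j,\Uc]^\top .
\]
The commutator $[\mathsf p_j,V]$ differentiates the coefficients of $V$, whose frequencies are $\lesssim M$. Therefore $M^{-1}[\mathsf p_j,V]$ satisfies \eqref{eq:small}. By Duhamel's formula, $M^{-1}[\mathsf p_j,\Uc]\approx0$, and so
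\[
M^{-1}|\xi+\eta|\,\Gamma\approx0 .
\]
Let $\Pi(\xi)$ be the projection that discards the time component and projects the spatial components onto $\xi^\perp$. We have $v^-(\eta)=-v^+(-\eta)$ and $\Pi(\eta)=\Pi(-\eta)$. Consequently, in front of $\Gamma$ we may replace $v^-(\eta)$ by $-v^+(\xi)$ and $\Pi(\eta)$ by $\Pi(\xi)$, up to small errors.

\emph{Step 3: Decoupling of the half-waves.} Up to \eqref{eq:small}, $V$ equals its principal part $JQ(a,\cdot)$. The off-diagonal blocks $V^{\pm\mp}$ of this part have kernels $O(|\widehat a(\xi-\eta)|)$. Define
\[
\mathsf R^\pm(\xi,\eta):=\pm\frac{V^{\pm\mp}(\xi,\eta)}{i(|\xi|+|\eta|)},\qquad Y^\pm:=X^\pm+\mathsf R^\pm X^\mp .
\]
Both $\mathsf R^\pm$ and $\partial_t\mathsf R^\pm$ satisfy \eqref{eq:small}, so $Y^\pm\approx X^\pm$. The identity $\pm i(|\nabla|\mathsf R^\pm+\mathsf R^\pm|\nabla|)=V^{\pm\mp}$ removes the off-diagonal block from the equation for $Y^\pm$. In the diagonal blocks, we evaluate the symbol at the output frequency, which again costs only \eqref{eq:small}. By \eqref{eq:Q}, we obtain
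\begin{equation}\label{eq:Y}
\partial_tY^\pm_\mu\approx\big(\pm i|\nabla|+w^\pm\big)Y_\mu^\pm\mp\tfrac12v_\mu^\pm(\nabla)\,\ad(a^\nu)Y^\pm_\nu .
\end{equation}
Here $v^\pm(\nabla)$ is the multiplier with symbol $v^\pm(\xi)$, and
\[
w^\pm(\xi,\eta):=\pm v_\nu^\pm(\xi)\,\ad\big(\widehat{a^\nu}(\xi-\eta)\big).
\]
The operator $w^\pm$ acts only on the color index and has norm $\lesssim R$. Let $\mathsf s^\pm(t,t')$ be the propagator of $\pm i|\nabla|+w^\pm$. It has norm $O(1)$.

\emph{Step 4: Polarizations.} The last term in \eqref{eq:Y} points in the null direction $v^\pm$. It is annihilated both by contraction with $v^\pm$ and by $\Pi$. The commutators of $w^\pm$ with $v^\pm(\nabla)$ and $\Pi(\nabla)$ satisfy \eqref{eq:small}. By Duhamel's formula,
\begin{equation}\label{eq:pol}
\begin{aligned}
v^{\pm,\mu}(\nabla)X_\mu^\pm(t)&\approx\mathsf s^\pm(t,0)\,v^{\pm,\mu}(\nabla)X_\mu^\pm(0),\\
\Pi(\nabla)X^\pm(t)&\approx\mathsf s^\pm(t,0)\,\Pi(\nabla)X^\pm(0).
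\end{aligned}
\end{equation}
The half-waves of $\iota f$ have spatial part $\widehat f/2$ and time component $\pm\xi\cdot\widehat f/(2|\xi|)$. Hence $v^{\pm,\mu}(\nabla)X^\pm_\mu(0)=0$. Together with Step 2, this proves the first two claims in \eqref{eq:goal}.

For any covectors $x$ and $y$, with $v^\pm=v^\pm(\xi)$, we have
\[
x^\nu y_\nu=\Pi(\xi)x\cdot\Pi(\xi)y+\tfrac12\big((v^{+,\nu}x_\nu)(v^{-,\mu}y_\mu)+(v^{-,\nu}x_\nu)(v^{+,\mu}y_\mu)\big).
\]
Apply this to the two indices of $\Gamma$. Both terms in the parentheses contain a contraction with $v^+(\xi)$, and both are small by what we just proved. By Step 2 and \eqref{eq:pol},
\begin{equation}\label{eq:trace}
\Gamma^\nu{}_\nu(t)\approx\mathsf s^+(t,0)\,\Gamma^\circ\,\mathsf s^-(t,0)^\top,\qquad\Gamma^\circ(\xi,\eta):=\mathbf 1_{\xi+\eta=0}\,\mathsf c(\xi)\sum_ae_a\otimes e_a,
\end{equation}
where
\[
\mathsf c(\xi):=\frac{d-1}4\Big(\frac M{\langle\xi\rangle}\Big)^{2s+d}\chi(\xi/N)^2\,\mathbf 1_{M/2<|\xi|_\infty\leq M}.
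\]

\emph{Step 5: Color rotations almost preserve $\Gamma^\circ$.} The free part of the evolution leaves $\Gamma^\circ$ fixed, since $|\xi|=|\eta|$ on its support. Therefore
\[
\mathsf s^+(t,0)\Gamma^\circ\mathsf s^-(t,0)^\top-\Gamma^\circ=\int_0^t\mathsf s^+(t,t')\big(w^+\Gamma^\circ+\Gamma^\circ(w^-)^\top\big)(t')\,\mathsf s^-(t,t')^\top dt'.
\]
Identify $\sum_ae_a\otimes e_a$ with the identity matrix. Since the inner product is invariant, $\ad(x)^\top=-\ad(x)$ for all $x\in\frkg_\C$. With $k=\xi+\eta$, the middle factor of the integrand has the kernel
\[
\ad\big(\widehat{a^\nu}(k)\big)\Big(v_\nu^+(\xi)\,\mathsf c(\xi-k)-v_\nu^+(\xi-k)\,\mathsf c(\xi)\Big).
\]
The expression in the large parentheses is $O(|k|/M)$, except at $O(|k|M^{d-1})$ points $\xi$ near the boundary of the shell, where it is $O(1)$. Since $|k|\lesssim M$, the squared Hilbert-Schmidt norm of the kernel is
\[
\lesssim\sum_k|\widehat a(k)|^2|k|M^{d-1}\lesssim R^2\rho_M^2M^d .
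\]
Thus $\Gamma^\nu{}_\nu\approx\Gamma^\circ$. Finally $[\Gamma^\circ]=0$, because $\sum_a[e_a,e_a]=0$. This proves the last claim in \eqref{eq:goal}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:mean}]
By Lemma \ref{lem:opposite} and \eqref{eq:meansupp},
\[
\|m_M^{\mathrm{op}}\|_{\Yc'}\lesssim\tau R^C\rho_MM^{1-2s}(\uM n_M)^{\sigma-1}\lesssim\tau R^CM^{-\theta_2+}.
\]
The bound in Lemma \ref{lem:equal} is also $\lesssim M^{-\theta_2+}$.
\end{proof}

\section{Nonlinear estimates}\label{sec:nonlinear}

We now solve the equation for the remainder.

\begin{proposition}[Well-posedness of the remainder equation]\label{prop:remainder}
Let $C$ be sufficiently large, $\|b\|_{H^\sigma}\leq S$, $R:=C(\Lambda+S)$, and $\tau\leq R^{-C}$. For every $N\leq\infty$, equation \eqref{eq:r} has a unique solution $r_N$ with $\|r_N\|_\Yc\leq R/2$. This solution is Lipschitz in $b$, and $r_N\to r_\infty$ in $\Yc$.
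\end{proposition}

The only estimate still missing is the one for the error terms \eqref{eq:error}.

\begin{lemma}[Error terms]\label{lem:error}
Under \eqref{eq:standing}, we have $\|\Ec_M(t)\|_{H^{\sigma-1}}\lesssim R^3M^{-\eps}$.
\end{lemma}

\begin{proof}
By \eqref{eq:atomic} and \eqref{eq:uniform}, for $j=0,1$,
\[
\|\partial^j\psi_L\|_{L^\infty}+\|\partial^ju_L\|_{L^\infty}\lesssim RL^{j-s+},\qquad\|\partial^j\Phi_L\|_{L^\infty}\lesssim RL^{j-p+}.
\]
Write $A_{<M}=a_M+y_M$, where
\[
y_M:=r_>+\sum_{\uM<L<M,\ L\geq M_0}u_L,\qquad r_>:=\pi_{>\uM}r .
\]
The term $\Nc'(a_M)u_M^\sharp$ is acceptable by \eqref{eq:uniform2}. The remaining terms in $\Ec_M$ are of three types.

\emph{Quadratic terms containing $\Phi$.} These form the difference $\sum_{\mathcal P_M}Q(u_L,u_{L'})-q_M$. Each summand has frequencies $\lesssim M$. One of its factors has scale $M$, the other has scale larger than $\uM$, and at least one of them is a $\Phi$. Since $p\geq s$, the $H^{\sigma-1}$-norm of the sum is
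\[
\lesssim R^2M^{\sigma+}\big(M^{-p-\gamma s}+M^{-s-\gamma p}\big)\lesssim R^2M^{-\theta_4+}.
\]

\emph{Quadratic terms containing $r$.} These are $Q(r_>,u_M)$ and $Q(u_M,r_>)$. By \eqref{eq:productM},
\begin{align*}
\|Q(r_>,u_M)\|_{H^{\sigma-1}}&\lesssim R^2M^{1-s+}\big(M^{\sigma-1-\gamma\sigma}+M^{-\gamma}\big),\\
\|Q(u_M,r_>)\|_{H^{\sigma-1}}&\lesssim R^2M^{-s+}\big(M^{(1-\gamma)(\sigma-1)}+1\big).
\end{align*}
Since $\sigma\geq1$, both are $\lesssim R^2M^{-\theta_1+}$.

\emph{Cubic terms.} Up to the order of the brackets, each has the form $u_M\,y\,x$, with $y\in\{y_M,u_M\}$ and $x\in\{a_M,y_M,u_M\}$. Both $x$ and $y$ have $L^\infty$-norm $\lesssim R$ and $H^{\sigma-1}$-norm $\lesssim R(1+M^{\sigma-1-s})M^{0+}$. Moreover $\|y\|_{L^2}\lesssim RM^{-\gamma s+}$, because $s<\sigma$. By \eqref{eq:productM} and \eqref{eq:product}, the $H^{\sigma-1}$-norm of the product is
\[
\lesssim R^3M^{-s+}\big(M^{\sigma-1-\gamma s}+1\big)\lesssim R^3\big(M^{-\theta_5+}+M^{-s+}\big).\qedhere
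\]
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:remainder}]
For $\|r\|_\Yc\leq R$, let $\mathcal M_N(r)$ be the solution of the linear wave equation whose source and data are the right-hand sides in \eqref{eq:r}. By \eqref{eq:fluct}, Proposition \ref{prop:mean}, and Lemma \ref{lem:error}, there is a constant $C'$ such that
\begin{equation}\label{eq:summand}
\big\|\Ec_M+\pi_{\leq M^{\gamma'}}q_M\big\|_{\Yc'}\lesssim(\Lambda+\tau R^{C'})M^{-\eps}.
\end{equation}
By \eqref{eq:product}, $\|\Nc(r)\|_{\Yc'}\lesssim\tau R^3$. The data have $\Hc^\sigma$-norm $\lesssim\Lambda+S$. If $C$ is large, then \eqref{eq:energy} gives
\[
\|\mathcal M_N(r)\|_\Yc\leq R/10\qquad\text{whenever }\|r\|_\Yc\leq R .
\]

On this complex ball, $\mathcal M_N$ is a uniform limit of continuous polynomials, so it is holomorphic. By Cauchy's estimate on complex lines, its derivative has norm at most $1/5$ on the ball of radius $R/2$. It is thus a contraction of that ball. This gives existence, uniqueness, and Lipschitz dependence on $b$.

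For fixed $M$ and sufficiently large $N$, the $M$-th summand in \eqref{eq:r} coincides with its value for $N=\infty$. By \eqref{eq:summand} and the convergence $P_{\leq N}b\to b$ in $H^\sigma$, the maps $\mathcal M_N$ converge uniformly to $\mathcal M_\infty$. Hence so do their fixed points.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $\Lambda$ be as in Proposition \ref{prop:objects} and let $r_N$ be as in Proposition \ref{prop:remainder}. Write $u_M^N(r)$ for the function $u_M$ in Definition \ref{def:ansatz}, and set
\[
A_{\leq N}:=r_N+\sum_{M\geq M_0}u_M^N(r_N),\qquad N\leq\infty .
\]
For finite $N$, Proposition \ref{prop:reduction} and Lemma \ref{lem:classical} give (i).

By \eqref{eq:uniform}, the series converges in $C^0_tL^\infty$, uniformly in $N$ and in the remainder. Almost surely $Z\in H^{s'}$ for all $s'<s$, and we have $p-\eps>s$. By \eqref{eq:uniform} and \eqref{eq:uniform2}, the series therefore also converges uniformly in $C^0_tH^{s'}\cap C^1_tH^{s'-1}$. For fixed $M$, the map $u_M^N$ is continuous and equals $u_M^\infty$ for large $N$. Since $r_N\to r_\infty$ in $\Yc$, we obtain (ii). The same argument gives continuity in $b$.

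Finally, Definition \ref{def:ansatz} and equation \eqref{eq:r} for $N=\infty$ involve neither $\chi$ nor the dictionaries. Given two choices of $\chi$, apply the uniqueness in Proposition \ref{prop:remainder} with the larger of the two values of $R$. This shows that the two limits agree on the shorter time interval, which proves (iii).
\end{proof}

\end{document}
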